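\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,framed,enumitem}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}

\title{\bfseries A Tight Lower Bound for\\ Distributed Correspondence Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

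\begin{document}
\maketitle

\begin{abstract}
We show that correspondence coloring with $\Delta+1$ colors cannot be solved in
$o(\sqrt{\Delta}/\log\Delta)+O(\log^* n)$ rounds of the \LOCAL model, even on trees and even with
randomization. Here $n$ is the number of nodes and $\Delta$ the maximum degree. This proves that the
$\widetilde O(\sqrt\Delta)+\log^* n$ algorithm of Fraigniaud, Heinrich, and Kosowski [FOCS '16] is
optimal up to polylogarithmic factors in $\Delta$.

More generally, we determine the tradeoff between colors and time. With $L$ colors, where
$\Delta<L\le\Delta^2$, the dependence on $\Delta$ is $\Delta/\sqrt L$ up to polylogarithmic factors.
In terms of $n$, we obtain lower bounds of $\Omega(\log n/\log\log n)$ deterministic and
$\Omega(\log\log n/\log\log\log n)$ randomized rounds. The first is tight on trees.

The main tool is a version of Marks' games in which each player has a secret target and uses a mixed
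strategy. It handles any number of rounds at once, with no loss per round.

The best previous bound was $\Omega(\log\Delta/\log\log\Delta)$ [Balliu et al., 2026]. That bound
also holds for ordinary coloring, to which ours does not extend.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

A graph of maximum degree $\Delta$ can be colored greedily with $\Delta+1$ colors, since each
neighbor of a node rules out only one color. This argument does not need the two endpoints of an edge
to use the same names for their colors. In \emph{correspondence coloring}~\cite{DP18}, also called
DP-coloring, every node has the palette $\{1,\dots,L\}$, and every edge $uv$ carries a bijection
$\pi_{uv}=\pi_{vu}^{-1}$ of the palette. The task is to choose colors $\varphi(v)$ such that
\[
  \pi_{uv}(\varphi(u))\neq\varphi(v)\qquad\text{for every edge } uv .
\]
Ordinary coloring is the case in which all bijections are the identity, and coloring from lists of
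size $L$ is also a special case.

We study the problem in the \LOCAL model~\cite{Lin92}. The $n$ nodes of the input graph have distinct
identifiers (IDs) and know the bijections on their own edges. They communicate along the edges in
synchronous rounds, with no limit on message size, and each node must output its own color. A
randomized algorithm must succeed with probability at least $1-1/n$.

Greedy coloring problems are the standard subroutine for harder ones. For example, Fischer,
Halld\'orsson, and Maus~\cite{FHM23} reduce $\Delta$-coloring of high-degree graphs to a constant
number of $(\deg+1)$-list coloring instances. As they point out, lower bounds were known for
$\Delta$-coloring, namely $\Omega(\log_\Delta n)$ deterministic and $\Omega(\log_\Delta\log n)$
randomized rounds~\cite{BFH16,CKP19}, while finding one for the greedy problem was a central open
question.

Greedy coloring can be solved in $f(\Delta)+O(\log^* n)$ rounds, so the question is how fast $f$ must
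grow. The algorithms have stood at $\sqrt\Delta$ for a decade.
\begin{quote}
\textbf{Fraigniaud, Heinrich, and Kosowski}~\cite{FHK16}: Correspondence coloring with $\Delta+1$
colors can be solved deterministically in $O(\sqrt\Delta\log^{5/2}\Delta+\log^* n)$ rounds.
\end{quote}
Later work removed logarithmic factors for list coloring and ordinary coloring~\cite{BEG18,MT20,FK26},
and Fuchs and Kuhn~\cite{FK26} name $o(\sqrt\Delta)$ as one of the main open questions of the area.
The first lower bound that grows with $\Delta$ is very recent. Balliu et al.~\cite{BBd26} show that
$O(\Delta)$-coloring needs $f(\Delta)=\Omega(\log\Delta/\log\log\Delta)$. This leaves an exponential
gap, also for correspondence coloring.

\subsection{Results}

We close this gap for correspondence coloring. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds whenever $2\le\Delta<L\le\Delta^2$. On
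$n$-node trees of maximum degree $\Delta$, correspondence coloring with $L$ colors requires at least
\[
  c\cdot\min\Big\{\frac{\Delta}{\sqrt L\,\log\Delta},\ \log_\Delta n\Big\}-2
  \qquad\text{and}\qquad
  c\cdot\min\Big\{\frac{\Delta}{\sqrt L\,\log\Delta},\ \log_\Delta\log n\Big\}-2
\]
rounds for deterministic and for randomized \LOCAL algorithms, respectively. This remains true if all
bijections belong to a fixed $2$-transitive group of permutations of the palette.
\end{theorem}

So the constraints can be very simple. If $L$ is a prime power, each edge may impose a single
inequality $\varphi(v)\ne a\,\varphi(u)+b$ over $\mathbb F_L$, with $a\ne0$.

Known algorithms match the first term of the minimum for every $L$, up to polylogarithmic factors.

\begin{corollary}\label{cor:tight}
For $\Delta<L\le\Delta^2/\log^3\Delta$, correspondence coloring with $L$ colors can be solved in
$(\Delta/\sqrt L)\cdot\poly\log\Delta+O(\log^* n)$ rounds. It cannot be solved in
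$o\big(\Delta/(\sqrt L\log\Delta)\big)+O(\log^* n)$ rounds, even with randomization. In particular,
with $\Delta+1$ colors the optimal dependence on $\Delta$ is $\widetilde\Theta(\sqrt\Delta)$.
\end{corollary}

Thus both classical exponents of the area are optimal for this problem: $\sqrt\Delta$ rounds for
$\Delta+1$ colors, and Linial's $\Delta^2$ colors for $O(\log^* n)$ rounds. We also obtain bounds in
terms of $n$ alone.

\begin{corollary}\label{cor:n}
The deterministic complexity of correspondence coloring with $\Delta+1$ colors on trees is
$\Theta(\log n/\log\log n)$. The randomized complexity is $\Omega(\log\log n/\log\log\log n)$.
\end{corollary}

The previous lower bounds were the square roots of these~\cite{BBd26}. Theorem~\ref{thm:main} also
compares directly with the bounds for $\Delta$-coloring. For $L=\Delta^{2-\eps}$ and
$\Delta\ge(\log n)^{2/\eps}$, it gives the same $\Omega(\log_\Delta n)$ deterministic bound, although
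the palette is far larger than the greedy algorithm needs.

On a tree, one can always rename the colors, starting from a root, so that every bijection becomes the
identity. Our hard instances are therefore instances of ordinary coloring in which the nodes do not
know this renaming. The result can be read as follows.

\begin{framed}
\centering
A $(\Delta+1)$-coloring algorithm that is polynomially faster than $\sqrt\Delta$\\
must make use of a common naming of the colors.
\end{framed}

\paragraph{What we do not prove.}
We obtain no new lower bound for ordinary $(\Delta+1)$-coloring or for list coloring. The proof needs
that, under the bijection of a typical edge, any two sets of order $\sqrt L$ colors are likely to
meet (Lemma~\ref{lem:id}(c)). This is false for the identity, as one sees by cutting the palette into
disjoint blocks.

\subsection{The Challenges of a Polynomial Lower Bound}\label{sec:challenges}

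Consider a node that has seen only part of what it needs in order to choose its color. Say that it
\emph{holds} a color on an edge if it can still end up with that color, whatever is revealed behind
that edge. The two endpoints of an edge never hold conflicting colors. At the end, a node holds its
own color on all of its edges. An adversary therefore wins if it can keep a node from holding any
color on all of its edges until the algorithm stops.

Hall's theorem lets the adversary deal with a \emph{small} set of candidate colors, by spending one
edge on each of them. With $\Delta$ colors there are enough edges for the whole palette, and this is
why $\Delta$-coloring is hard~\cite{Mar16,BBKO22}. With more colors, the node can escape by holding a
\emph{large} set of colors on almost all of its edges. Balliu et al.~\cite{BBd26} let the size of these
sets grow by a polylogarithmic factor for each round, which limits their bound to
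$\log\Delta/\log\log\Delta$.

We keep the size fixed at $S\approx\sqrt L$. Two sets of this size probably meet under a random
bijection, so it seems that two neighbors cannot both hold such a set. But the nodes know the
bijection, and they may have had many rounds in which to negotiate disjoint sets. For any one edge
they can easily do so. We have to show that a node cannot negotiate successfully with many neighbors
at once. Moreover, the number of neighbors needed for this must not grow with the length of the
negotiation, or else the exponent of the final bound suffers.

Our solution is a game on a single edge. Each endpoint secretly draws a target set and tries to hold
it. Since the targets are drawn in advance and independently, they probably conflict, and then one
endpoint fails, however long the game lasts. The minimax theorem turns this into a randomized way of
building the neighbor that defeats \emph{every} target with probability $1/4$. A group of
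$O(S\log L)$ edges that play independently then defeats all $L^S$ targets at once. We need one such
group for each round, and there is room for $\Omega(\Delta/(\sqrt L\log L))$ groups.

\subsection{Related Work}\label{sec:related}

The closest work is that of Balliu et al.~\cite{BBd26}, and we use its framework. The sets $K_i$ of
Definition~\ref{def:held} are the outputs of their ``forward pass''. Our obstacle to flexibility in
Definition~\ref{def:flexible} is essentially their ``witness''. The idea of reserving one layer of
ports for each round is also theirs. The use of Hall's theorem goes back to the round elimination fixed
point for $\Delta$-coloring~\cite{BBKO22}. What is new here is the randomized game of
Lemma~\ref{lem:strategy}, and the way in which Lemmas~\ref{lem:product} and~\ref{lem:extend} combine
it with witnesses of a fixed size.

Games in which two players build the two sides of an edge, together with strategy stealing, are due to
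Marks~\cite{Mar16}. Brandt et al.~\cite{BCG22} brought them to the \LOCAL model and introduced ID
graphs for this purpose. Those games have perfect information and pure strategies. Ours give the
players private types, in the manner of games with incomplete information~\cite{AM95}. The proof of
Lemma~\ref{lem:product} follows the standard argument for parallel repetition of single-prover
interactive proofs~\cite[Appendix~C]{Gol99}. Random bijections are the usual source of hard instances
for correspondence coloring; see~\cite{Ber16}.

Linial~\cite{Lin92} proved the $\Omega(\log^* n)$ lower bound for coloring and gave an
$O(\Delta^2)$-coloring algorithm with that running time. Naor~\cite{Nao91} extended the lower bound to
randomized algorithms. A polynomial lower bound, $\Omega(\Delta^{1/3})$, was known in the much weaker
model in which a node receives only the \emph{set} of messages sent to it~\cite{HKMS16}.

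The first algorithm sublinear in $\Delta$ is due to Barenboim~\cite{Bar16}. The algorithm
of~\cite{FHK16} solves the more general $(l,d)$-\emph{conflict coloring} problem for $l/d>\Delta$.
There the lists have size $l$, and on each edge a color conflicts with at most $d$ colors.
Correspondence coloring is an instance with $d=1$. Replacing each color by $d$ copies shows that
Theorem~\ref{thm:main} holds for every $d$, with $l=Ld$. The authors of~\cite{FHK16} observed that
$\sqrt\Delta$ seems to be the limit of their method. Our result shows that it is the limit for their
problem.

\subsection{Outline}

Section~\ref{sec:prelim} introduces ID graphs and views. Section~\ref{sec:adversary} presents the
adversary and states the properties of its steps. Section~\ref{sec:details} proves these properties
and derives Theorem~\ref{thm:main}. The ID graph is constructed in Section~\ref{sec:idgraph}, and the
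corollaries are proved in Section~\ref{sec:upper}.

\section{ID Graphs, Views \& Notation}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$. The symbol $\log$ denotes the binary logarithm. We assume that $\Delta$
is larger than a suitable absolute constant and that $\Delta<L\le\Delta^2$. We fix a $2$-transitive
group $\Gamma$ of permutations of $[L]$, for instance the full symmetric group. Throughout,
\[
  S=\lceil 8\sqrt L\,\rceil\qquad\text{and}\qquad B=\lceil 20\,S\ln L\rceil .
\]
An \emph{$S$-set} is a set of exactly $S$ colors. The elements of $[\Delta]$ are called \emph{ports}.

\subsection{The ID Graph}

An \emph{ID graph} is a simple graph $H$ whose vertices are IDs. Each edge $uv$ is labeled with a
port $i$, in which case we call it an \emph{$i$-edge}, and with a bijection
$\pi_{uv}=\pi_{vu}^{-1}\in\Gamma$. A set $W\subseteq V(H)$ is \emph{large} if
$|W|\ge|V(H)|/(2\Delta)$.

\begin{lemma}[ID graph]\label{lem:id}
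For every integer $t\ge1$ there is a nonempty ID graph $H$ of girth greater than $2t+1$, with
$V(H)\subseteq[N]$ for some $N\le\Delta^{25t}$, such that the following hold for every port $i$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item Every vertex is incident to an $i$-edge.
\item If $W$ is large and each $w\in W$ is given a color $c_w$, then some $i$-edge $uv$ inside $W$
has $\pi_{uv}(c_u)=c_v$.
\item If $W$ is large and each $w\in W$ independently draws an $S$-set $U_w$ from an arbitrary
distribution of its own, then some $i$-edge $uv$ inside $W$ has
$\Pr[\pi_{uv}(U_u)\cap U_v\ne\emptyset]>1/2$.
\end{enumerate}
\end{lemma}

The proof is a routine random construction, and we defer it to Section~\ref{sec:idgraph}.

\subsection{Views}

Fix $t\ge1$ and a graph $H$ from Lemma~\ref{lem:id}. Consider the infinite $\Delta$-regular tree in
which each node has one $i$-edge for every port $i$. A \emph{labeling} of this tree, or of a subtree,
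assigns to each node an ID so that $i$-edges are mapped to $i$-edges of $H$. By
Lemma~\ref{lem:id}(a), a labeling of a subtree extends to the whole tree.

An \emph{$r$-view} is a labeling of the ball of radius $r$ around a root, taken up to
port-preserving isomorphism. In particular, a $0$-view is an ID. Two $r$-views $x,y$ are
\emph{$i$-adjacent}, written $x\sim_i y$, if some labeling of the whole tree has them as the views of
the two endpoints of an $i$-edge. We then write $\pi_{xy}$ for the bijection between their root IDs.

\begin{observation}\label{obs:views}
For every $r\ge0$ the following hold.
\begin{enumerate}[label=(\roman*),noitemsep]
\item For every port $i$, every $r$-view is $i$-adjacent to some $r$-view.
\item The $(r+1)$-views are in bijection with the tuples $(x;y_1,\dots,y_\Delta)$ of $r$-views with
$y_i\sim_i x$ for all $i$. Here $x$ is the $r$-view of the root and $y_i$ is the $r$-view of its
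neighbor at port $i$.
\item We have $(x;y_1,\dots,y_\Delta)\sim_i(x';y'_1,\dots,y'_\Delta)$ if and only if $y_i=x'$ and
$y'_i=x$.
\end{enumerate}
\end{observation}

\begin{proof}
Part (i) follows by extending the labeling. For (ii), the view $y_i$ adds to $x$ exactly the IDs at
distance $r+1$ behind port $i$. These positions are disjoint for different ports, and no edge joins
two of them. For (iii), the balls of radius $r+1$ around the two endpoints of an $i$-edge overlap in
the union of the two balls of radius $r$. The stated condition says that the two labelings agree
there. In that case they combine into a labeling of a subtree, which extends to the whole tree.
\end{proof}

We call $(x;y_1,\dots,y_\Delta)$ an \emph{extension} of $x$ that \emph{uses $y_i$ at port $i$}.

\section{The Lower Bound}\label{sec:adversary}

A function $A$ from $t$-views to $[L]$ is a \emph{coloring rule} if $\pi_{xy}(A(x))\ne A(y)$ whenever
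$x\sim_i y$ for some port $i$. An algorithm that takes $t-1$ rounds yields a coloring rule, as we
check in Section~\ref{sec:mainproof}. The heart of the paper is therefore the following statement.

\begin{proposition}\label{prop:core}
If $t\ge1$ and $(t+1)B\le\Delta$, then there is no coloring rule on $t$-views.
\end{proposition}

Suppose for a contradiction that $(t+1)B\le\Delta$ and that $A$ is a coloring rule.

\subsection{Definitions and Port Classification}

We first define the colors that a view holds on a port, following~\cite{BBd26}.

\begin{definition}[Held colors]\label{def:held}
For a $t$-view $x$, let $K_i(x)=\{A(x)\}$ for every port $i$. For $r=t-1,\dots,0$ and $r$-views
$x\sim_i y$, let
\[
  K_i(x,y)=\bigcup_{X}K_i(X)\qquad\text{and}\qquad K_i(x)=\bigcap_{y'\sim_i x}K_i(x,y'),
\]
where $X$ ranges over the extensions of $x$ that use $y$ at port $i$.
\end{definition}

\begin{observation}\label{obs:disjoint}
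Let $x\sim_i y$ be $r$-views with $r\le t$. Then $\pi_{xy}(K_i(x))\cap K_i(y)=\emptyset$. If $r<t$,
then also $\pi_{xy}(K_i(x,y))\cap K_i(y,x)=\emptyset$.
\end{observation}

\begin{proof}
We use downward induction on $r$. For $r=t$ the claim says that $A$ is a coloring rule. Let $r<t$. If
$X$ extends $x$ using $y$ at port $i$, and $Y$ extends $y$ using $x$ at port $i$, then $X\sim_i Y$ by
Observation~\ref{obs:views}(iii). Hence $\pi_{xy}(K_i(X))\cap K_i(Y)=\emptyset$. Taking unions gives
the second claim. The first follows because $K_i(x)\subseteq K_i(x,y)$ and $K_i(y)\subseteq K_i(y,x)$.
\end{proof}

Port $i$ \emph{can block} color $c$ at $x$ if $c\notin K_i(x)$. If $x$ is an $r$-view with $r<t$,
this means that there is a view $y\sim_i x$ such that $c\notin K_i(X)$ for every extension $X$ that
uses $y$ at port $i$. We say that such a $y$ \emph{blocks} $c$.

Fix disjoint sets of ports $Q_0,P_0,P_1,\dots,P_{t-1}$, each of size $B$, and let
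$Q_{r+1}=Q_r\cup P_r$. In round $r$ of the construction, the ports play three different roles.
\begin{itemize}[noitemsep]
\item The ports in $P_r,\dots,P_{t-1}$ are \emph{committed}. Each follows a strategy chosen in advance.
\item The ports in $Q_r$ are \emph{free}. They choose after the committed ports have done so.
\item The ports outside $Q_t$ are \emph{idle} and play no part in the argument.
\end{itemize}

\begin{definition}[Flexible views]\label{def:flexible}
An $r$-view $x$ is \emph{flexible} if every set of at most $S$ colors can be matched to distinct ports
of $Q_r$ so that each port can block its color at $x$.
\end{definition}

Port $i$ can block some color of a set $U$ exactly when $U\not\subseteq K_i(x)$. So by Hall's theorem,
an $r$-view $x$ that is not flexible has a set of colors $U$ with
\begin{equation}\label{eq:hall}
  |U|\le S\qquad\text{and}\qquad \big|\{i\in Q_r: U\not\subseteq K_i(x)\}\big|<|U| .
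\end{equation}
No $t$-view $x$ is flexible, because no port can block $A(x)$. We will nevertheless construct a
flexible $t$-view.

\begin{definition}[The game on a port]\label{def:game}
Let $u$ be an ID and let $i\in P_r$. The \emph{game at $(u,i)$} is played by an \emph{inner} and an
\emph{outer} player, who build views $x_0,\dots,x_r$ and $y_0,\dots,y_r$, respectively. We set
$x_0=u$, and the outer player chooses $y_0\sim_i u$. For $j=0,\dots,r-1$, knowing the history
$(x_0,y_0,\dots,x_j,y_j)$, the players simultaneously choose
\begin{itemize}[noitemsep]
\item (inner) an extension $x_{j+1}$ of $x_j$ that uses $y_j$ at port $i$, and
\item (outer) an extension $y_{j+1}$ of $y_j$ that uses $x_j$ at port $i$.
\end{itemize}
The inner player \emph{secures} an $S$-set $U$ if $U\subseteq K_i(x_r,y_r)$.
\end{definition}

By Observation~\ref{obs:views}, both players always have a move, and $x_j\sim_i y_j$ for all $j$. A
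\emph{pure strategy} assigns a move to each history; a pure outer strategy also specifies $y_0$. There
are finitely many pure strategies. A distribution $\sigma$ over pure outer strategies is \emph{safe}
if, for every $S$-set $U$ and every pure inner strategy, the inner player secures $U$ against $\sigma$
with probability at most $3/4$.

\subsection{The Adversary \& Intuition}

The adversary grows the view of a single node, one layer per round, and keeps it flexible. We fix an
order on all views, so that ``first'' is well defined.

\begin{algorithm}[H]\caption{The adversary}\label{alg:adv}
\begin{algorithmic}[1]
\STATE Choose an ID $u$ that is flexible as a $0$-view and has a safe strategy $\sigma_i$ at $(u,i)$
for every $i\in P_0\cup\dots\cup P_{t-1}$. Set $x_0=u$.
\STATE For each such port $i$, independently draw a pure strategy $\tau_i$ from $\sigma_i$.
\FOR{$j=0,\dots,t-1$}
\STATE Each committed port $i$ takes the view $y_{j,i}$ that $\tau_i$ plays after the history
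$(x_0,y_{0,i},\dots,x_{j-1},y_{j-1,i})$. Each idle port $i$ takes the first view $y_{j,i}\sim_i x_j$.
\STATE The free ports take the first tuple of views $y_{j,i}\sim_i x_j$ that makes
$x_{j+1}=(x_j;y_{j,1},\dots,y_{j,\Delta})$ flexible. If there is none, they take the first tuple of
such views.
\ENDFOR
\end{algorithmic}
\end{algorithm}

For a port $i\in P_r$, the sequence $(x_0,y_{0,i},\dots,x_r,y_{r,i})$ is a legal play of the game at
$(u,i)$. In this play, all the other ports together act as the inner player. The group $P_r$ spends
rounds $0,\dots,r$ making sure that the root holds no large set in round $r$. After that it is no
longer needed for this purpose and joins the free ports.

\subsection{Our Steps in a Nutshell}

\paragraph{Line 1 (the root).}
The first lemma is the main step. It is the only place where we use Lemma~\ref{lem:id}(c), and its
conclusion does not depend on the length of the game.

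\begin{lemma}[Safe strategies]\label{lem:strategy}
For every port $i\in P_0\cup\dots\cup P_{t-1}$, the set of IDs $u$ that have no safe strategy at
$(u,i)$ is not large.
\end{lemma}

A union bound over the ports then gives a suitable root.

\begin{lemma}\label{lem:root}
There is an ID $u$ as required in Line~1.
\end{lemma}

\paragraph{Lines 2 and 4 (the committed ports).}
The root's view depends on all the strategies at once, so the games on different ports are not
independent. Even so, the failure probabilities multiply.

\begin{lemma}[Many games at once]\label{lem:product}
For every $r<t$, every $S$-set $U$ and every $J\subseteq P_r$,
\[
  \Pr\big[\,U\subseteq K_i(x_r,y_{r,i})\text{ for all } i\in J\,\big]\le(3/4)^{|J|}.
\]
\end{lemma}

\paragraph{Line 5 (the free ports).}
Suppose that the free ports cannot keep the view flexible. Then we can block the colors found so far
and find new ones, again and again. This accumulates a large set that is held on almost all ports of
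$P_r$, which is exactly what the committed ports prevent.

\begin{lemma}[Staying flexible]\label{lem:extend}
Let $r<t$, let $x$ be a flexible $r$-view, and fix views $y_i\sim_i x$ for all ports $i\notin Q_r$.
Suppose that for every $S$-set $U$, at least $2S$ ports $i\in P_r$ have $U\not\subseteq K_i(x,y_i)$.
Then there are views $y_i\sim_i x$ for $i\in Q_r$ such that $(x;y_1,\dots,y_\Delta)$ is flexible.
\end{lemma}

\section{The Lower Bound: Details of the Construction}\label{sec:details}

\subsection{Detailed Steps \& Analysis}

\subsubsection{Line 1: Safe Strategies and the Root}

\begin{proof}[Proof of Lemma~\ref{lem:strategy}]
Let $i\in P_r$, and let $W$ be the set of IDs with no safe strategy at port $i$. For $w\in W$,
consider the following finite zero-sum game. One side chooses a pure outer strategy at $(w,i)$. The
other side chooses a pair $(U,\rho)$ of an $S$-set and a pure inner strategy, and receives $1$ if
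$\rho$ secures $U$, and $0$ otherwise. Since $w$ has no safe strategy, the value of this game exceeds
$3/4$. By the minimax theorem there is a random pair $(U_w,\rho_w)$ such that
\begin{equation}\label{eq:secure}
  \Pr[\rho_w\text{ secures }U_w]>3/4\qquad\text{against every pure outer strategy at }(w,i).
\end{equation}
Draw these pairs independently for all $w\in W$.

Suppose that $W$ is large. By Lemma~\ref{lem:id}(c), there is an $i$-edge $uv$ inside $W$ with
\begin{equation}\label{eq:clash}
  \Pr[\pi_{uv}(U_u)\cap U_v\ne\emptyset]>1/2 .
\end{equation}
We let $\rho_u$ and $\rho_v$ play against each other. That is, we set $x_0=u$ and $y_0=v$, and we let
$\rho_u$ build the views $x_j$ while $\rho_v$ builds the views $y_j$. The rules of
Definition~\ref{def:game} are symmetric once $x_0$ and $y_0$ are fixed. So $\rho_v$, with the opening
move $v$, is a pure outer strategy at $(u,i)$, and it is independent of $(U_u,\rho_u)$. The same holds
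with $u$ and $v$ exchanged. By~\eqref{eq:secure}, each of the events
\[
  U_u\subseteq K_i(x_r,y_r)\qquad\text{and}\qquad U_v\subseteq K_i(y_r,x_r)
\]
has probability greater than $3/4$. Hence both occur with probability greater than $1/2$. Whenever
both occur, Observation~\ref{obs:disjoint} gives $\pi_{uv}(U_u)\cap U_v=\emptyset$. This
contradicts~\eqref{eq:clash}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:root}]
For $i\in Q_0$, let $W_i$ be the set of IDs $w$ with $K_i(w)\ne\emptyset$, and choose a color
$c_w\in K_i(w)$ for each of them. By Observation~\ref{obs:disjoint}, no $i$-edge $uv$ inside $W_i$ has
$\pi_{uv}(c_u)=c_v$. So $W_i$ is not large, by Lemma~\ref{lem:id}(b).

For $i\in P_0\cup\dots\cup P_{t-1}$, let $W_i$ be the set from Lemma~\ref{lem:strategy}. There are at
most $\Delta$ sets $W_i$, and each has fewer than $|V(H)|/(2\Delta)$ elements. So some ID $u$ lies in
none of them. It has all the required safe strategies. It is also flexible, since each of the
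$B\ge S$ ports in $Q_0$ can block every color at $u$.
\end{proof}

\subsubsection{Lines 2 and 4: The Committed Ports}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
For $0\le j\le r$, let $\cF_j$ be the record of all moves made by committed ports in rounds
$0,\dots,j$. The idle and free ports choose deterministically, so $\cF_j$ determines
$x_0,\dots,x_{j+1}$. For $i\in J$ it therefore determines the history
$h_{j,i}=(x_0,y_{0,i},\dots,x_j,y_{j,i})$.

Fix a possible value of $\cF_j$. It occurs if and only if each strategy $\tau_i$ makes its recorded
moves in response to the recorded views of the root. This is an intersection of events, each of which
concerns a single $\tau_i$. Hence, conditioned on $\cF_j$, the strategies remain independent. For
$i\in J$, the strategy $\tau_i$ then has the law of $\sigma_i$ conditioned on being consistent with
$h_{j,i}$.

For a history $h$ that is consistent with some strategy in the support of $\sigma_i$, let $\phi_i(h)$
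be the largest probability with which an inner player, continuing from $h$, secures $U$ against
$\sigma_i$ conditioned on being consistent with $h$. This quantity has three properties.
\begin{enumerate}[noitemsep]
\item $\E[\phi_i(h_{0,i})]\le3/4$. Indeed, $\sigma_i$ is safe, and one inner strategy is to continue
optimally after seeing $y_{0,i}$.
\item $\E[\phi_i(h_{j+1,i})\mid\cF_j]\le\phi_i(h_{j,i})$ for $j<r$. Indeed, one way to continue from
$h_{j,i}$ is to play the view $x_{j+1}$, which $\cF_j$ has fixed, and to play optimally afterwards.
\item $\phi_i(h_{r,i})$ is the indicator of the event $U\subseteq K_i(x_r,y_{r,i})$.
\end{enumerate}
Let $\Phi_j=\prod_{i\in J}\phi_i(h_{j,i})$. The factors of $\Phi_0$ are independent, so
$\E[\Phi_0]\le(3/4)^{|J|}$. Given $\cF_j$, the history $h_{j+1,i}$ depends only on $\tau_i$. So the
factors of $\Phi_{j+1}$ are conditionally independent, and $\E[\Phi_{j+1}\mid\cF_j]\le\Phi_j$. It
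follows that $\E[\Phi_r]\le(3/4)^{|J|}$, which is the claim.
\end{proof}

\subsubsection{Line 5: The Free Ports}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Suppose that no choice at the ports of $Q_r$ gives a flexible extension. We grow a set of colors $Z$
and a set of ports $D\subseteq P_r$, both initially empty, maintaining the invariant
\begin{equation}\label{eq:inv}
  |D|\le|Z|\qquad\text{and}\qquad Z\subseteq K_i(x,y_i)\quad\text{for all } i\in P_r\setminus D .
\end{equation}

As long as $|Z|<S$, we do the following. Since $x$ is flexible, we can match the colors of $Z$ to
distinct ports of $Q_r$ that can block them. At each matched port, choose a view that blocks the
matched color. At the other ports of $Q_r$, choose any adjacent view. Together with the fixed views at
the ports outside $Q_r$, this gives an extension $X$ of $x$.

By assumption, the $(r+1)$-view $X$ is not flexible. So by~\eqref{eq:hall} there is a set $U$ of at
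most $S$ colors such that
\[
  I=\{i\in Q_{r+1}:U\not\subseteq K_i(X)\}\qquad\text{satisfies}\qquad |I|<|U| .
\]
The $|U\cap Z|$ ports that are matched to the colors of $U\cap Z$ all lie in $I\cap Q_r$. Therefore
\[
  |I\cap P_r|<|U|-|U\cap Z|=|U\setminus Z| ,
\]
and in particular $U\setminus Z\neq\emptyset$. For $i\in P_r\setminus I$ we have
$U\subseteq K_i(X)\subseteq K_i(x,y_i)$, because $X$ uses $y_i$ at port $i$. So if we add $U$ to $Z$
and add $I\cap P_r$ to $D$, then~\eqref{eq:inv} is preserved and $Z$ grows.

When the process stops, $S\le|Z|<2S$, and hence $|D|<2S$. By~\eqref{eq:inv}, any $S$-set contained in
$Z$ lies in $K_i(x,y_i)$ for all but fewer than $2S$ ports $i\in P_r$. This contradicts the hypothesis
of the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:core} and Theorem~\ref{thm:main}}\label{sec:mainproof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
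Run Algorithm~\ref{alg:adv}, which is possible by Lemma~\ref{lem:root}. Call round $r$ \emph{bad} if
there are an $S$-set $U$ and a set $J\subseteq P_r$ of size $B-2S$ such that
$U\subseteq K_i(x_r,y_{r,i})$ for all $i\in J$.

We have $t,B\le\Delta<L$. So there are at most $L$ choices for $r$, at most $L^S$ choices for $U$, and
at most $\binom{B}{2S}\le L^{2S}$ choices for $J$. Also $B-2S\ge18\,S\ln L$ and $3/4\le e^{-1/4}$. By
Lemma~\ref{lem:product}, the probability that some round is bad is at most
\[
  L^{3S+1}\,(3/4)^{B-2S}\le L^{4S}\cdot L^{-4.5S}<1 .
\]

Fix an outcome with no bad round. In each round $r$, every $S$-set $U$ then has
$U\not\subseteq K_i(x_r,y_{r,i})$ for more than $2S$ ports $i\in P_r$. So Lemma~\ref{lem:extend} shows
that $x_{r+1}$ is flexible whenever $x_r$ is. Since $x_0$ is flexible, so is $x_t$. But no $t$-view is
flexible, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
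For bounded $\Delta$ the statement is trivial if $c$ is small enough. So let $\Delta$ be large. Let
$t\ge1$ satisfy $(t+1)B\le\Delta$, take $H$ and $N$ from Lemma~\ref{lem:id}, and suppose that
$n\ge N$.

\emph{Instances.} Let $x\sim_i y$ be $t$-views. Their union is a labeled tree of diameter $2t+1$.
Consecutive edges of a path in this tree have different ports, so the path is mapped to a
non-backtracking walk in $H$. As the girth of $H$ exceeds $2t+1$, all IDs in the tree are distinct.
Give each edge its bijection from $H$. Then attach a path to one leaf, with unused IDs from $[n]$ and
identity bijections, so that there are exactly $n$ nodes. The result is a valid instance $G_{x,y}$ on
a tree of maximum degree $\Delta$.

In $t-1$ rounds, the root of $x$ can learn only the inputs of the nodes within distance $t-1$. These
inputs, including the bijections on the incident edges, are determined by $x$. The same holds for $y$.

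\emph{Deterministic algorithms.} For an algorithm with at most $t-1$ rounds, let $A(x)$ be the output
of a root with view $x$. Correctness on all the instances $G_{x,y}$ makes $A$ a coloring rule, which
contradicts Proposition~\ref{prop:core}. So at least $t$ rounds are needed. We may take
\[
  t=\min\big\{\lfloor\Delta/B\rfloor-1,\ \lfloor\tfrac1{25}\log_\Delta n\rfloor\big\},
\]
and there is nothing to prove if this is less than $1$. Since $B=O(\sqrt L\log\Delta)$, the first
bound follows.

\emph{Randomized algorithms.} We use the derandomization argument of~\cite{CKP19}. A pair
$x\sim_i y$ is determined by the set of edges of $H$ that it uses, together with its oriented central
edge. So there are at most $N^2\,2^{N^2/2}<2^{N^2}$ instances $G_{x,y}$. Suppose that $n\ge2^{N^2}$,
and give every ID in $[n]$ an independent random string. On each instance the algorithm fails with
probability at most $1/n$. So some choice of the strings works for all instances at once. With these
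strings fixed, an algorithm with at most $t-1$ rounds again gives a coloring rule. As
$N^2\le\Delta^{50t}$, we may take
$t=\min\{\lfloor\Delta/B\rfloor-1,\lfloor\frac1{50}\log_\Delta\log n\rfloor\}$, and the second bound
follows.
\end{proof}

\section{Construction of the ID Graph}\label{sec:idgraph}

We now prove Lemma~\ref{lem:id}. The choice $S\approx\sqrt L$ comes from the following fact.

\begin{observation}\label{obs:birthday}
If $U$ and $U'$ are $S$-sets and $\pi$ is uniform in $\Gamma$, then
$\Pr[\pi(U)\cap U'=\emptyset]\le1/64$.
\end{observation}

\begin{proof}
Let $Y=|\pi(U)\cap U'|$. Since $\Gamma$ is $2$-transitive and $S\le L$,
\[
  \E[Y]=\frac{S^2}{L}\ge64\qquad\text{and}\qquad
  \E[Y(Y-1)]=\frac{S^2(S-1)^2}{L(L-1)}\le\E[Y]^2 .
\]
So $\operatorname{Var}Y\le\E[Y]$, and Chebyshev's inequality gives $\Pr[Y=0]\le1/\E[Y]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:id}]
Let $d=\Delta^8$ and $N=2d^{2t+1}\le\Delta^{25t}$. On the vertex set $[N]$, make each pair an edge
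independently with probability $d/N$. Give each edge a uniform port and a uniform bijection from
$\Gamma$, all independently.

Fix a port $i$ and a set $W$ with $|W|\ge N/(4\Delta)$. The expected number of $i$-edges inside $W$ is
\[
  \mu=\binom{|W|}{2}\frac{d}{N\Delta}\ge\frac{N\Delta^5}{64} .
\]
We apply the Chernoff bounds of Lemma~\ref{lem:chernoff} in two situations.
\begin{enumerate}
\item Fix colors $c_w$ for $w\in W$. The number of $i$-edges $uv$ inside $W$ with $\pi_{uv}(c_u)=c_v$
has mean $\mu/L\ge N\Delta^3/64$. It therefore exceeds $N$, except with probability
$\exp(-\Omega(N\Delta^3))$.
\item Fix $S$-sets $U_w$ for $w\in W$. Say that an $i$-edge $uv$ inside $W$ \emph{clashes} if
$\pi_{uv}(U_u)\cap U_v\ne\emptyset$. By Observation~\ref{obs:birthday}, the expected number of
clashing edges is at least $63\mu/64$, and that of the other $i$-edges inside $W$ is at most $\mu/64$.
Except with probability $\exp(-\Omega(\mu))$, the former number is at least $0.49\mu$ and the latter
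is at most $\mu/4$. The clashing edges then outnumber the others by more than $N$.
\end{enumerate}
The number of choices of $i$, $W$ and the assignment is at most
$\Delta\big((L+1)^N+(L^S+1)^N\big)=\exp(O(N\Delta\log\Delta))$. So for large $\Delta$, with
probability at least $3/4$ both conclusions hold for all choices.

The expected number of cycles of length at most $2t+1$ is at most
$\sum_{k=3}^{2t+1}d^k/(2k)\le N/2$. So with probability at least $1/2$ there are at most $N$ of them.
Fix an outcome with both properties, and delete one edge from each such cycle. The girth now exceeds
$2t+1$. Since we deleted at most $N$ edges, the following still holds for every $i$ and every $W$ with
$|W|\ge N/(4\Delta)$. The conclusion of (b) is true, and for every assignment of $S$-sets, more than
half of the $i$-edges inside $W$ clash. In particular, there is at least one such edge. By linearity
of expectation, the conclusion of (c) is true as well.

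It remains to ensure (a). As long as some vertex has no $i$-edge for some port $i$, delete it and
charge it to $i$. The vertices charged to one port $i$ span no $i$-edge, so there are fewer than
$N/(4\Delta)$ of them. Hence at least $3N/4$ vertices survive. They induce the graph $H$, which
satisfies (a). Every large subset of $V(H)$ has at least $N/(4\Delta)$ elements, so $H$ also satisfies
(b) and (c).
\end{proof}

\section{Matching Upper Bounds}\label{sec:upper}

The upper bounds in the two corollaries are combinations of known algorithms. Besides the result
quoted in the introduction, we use the following three.

\begin{lemma}[\cite{Lin92}]\label{lem:linial}
Given an orientation of outdegree at most $\beta$, a proper $O(\beta^2)$-coloring can be computed
deterministically in $O(\log^* n)$ rounds. In particular, so can an $O(\Delta^2)$-coloring.
\end{lemma}

\begin{lemma}[\cite{BEG18}, in the form stated in~\cite{MT20,FK26}]\label{lem:arb}
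Given a proper $O(\Delta^2)$-coloring and an integer $1\le\beta\le\Delta$, the nodes can be
partitioned deterministically in $O(\Delta/\beta+\log^*\Delta)$ rounds into $O(\Delta/\beta)$ parts,
each with an orientation of outdegree at most $\beta$.
\end{lemma}

\begin{lemma}[\cite{FHK16}]\label{lem:fhk}
Let $\beta$ be at least a suitable constant. Given a proper $O(\Delta^2)$-coloring and an orientation
of outdegree at most $\beta$, every $(l,d)$-conflict coloring instance with
$l/d\ge10\beta^2\ln\Delta$ can be solved deterministically in $O(\log^*\Delta)$ rounds.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
For the lower bound, apply Theorem~\ref{thm:main} with $\log n=\Delta^{\Delta}$. Then the first term
attains the minimum, and this term is at least $\sqrt{\log\Delta}$, while
$\log^* n=O(\log^*\Delta)$.

For the upper bound, we may assume that $\Delta$ is large. If $L\le2\Delta$, use the
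$O(\sqrt\Delta\log^{5/2}\Delta+\log^* n)$-round algorithm of~\cite{FHK16}. Otherwise, compute an
$O(\Delta^2)$-coloring, and apply Lemma~\ref{lem:arb} with
$\beta=\lfloor\sqrt{L/(20\ln\Delta)}\rfloor$. Color the parts one after another. When a part is
processed, each of its nodes still has at least $L-\Delta\ge10\beta^2\ln\Delta$ available colors, so
Lemma~\ref{lem:fhk} applies with $d=1$. The total number of rounds is
$O\big((\Delta/\sqrt L)\sqrt{\log\Delta}\,\log^*\Delta+\log^* n\big)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:n}]
For the lower bounds, apply Theorem~\ref{thm:main} with $L=\Delta+1$. Take
$\Delta=\lceil\log^2 n\rceil$ in the deterministic case and $\Delta=\lceil(\log\log n)^2\rceil$ in
the randomized case.

For the upper bound, we use the decomposition of Barenboim and Elkin~\cite{BE10}. Let
$\beta=\lceil\log^{1/4}n\rceil+2$, and repeatedly remove all nodes of degree at most $\beta$. In a
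forest, at most a $2/(\beta+1)$ fraction of the nodes survives each step. So the tree is exhausted after
$O(\log n/\log\log n)$ steps. Orient each edge away from the endpoint that is removed first, breaking
ties by ID. The outdegree is at most $\beta$, so Lemma~\ref{lem:linial} gives a proper
$O(\sqrt{\log n})$-coloring. Now run the greedy algorithm, one color class per round.
\end{proof}

\appendix
\section{Concentration Inequalities}

We use the following standard Chernoff bounds; see~\cite[Chapter~4]{MU05}.

\begin{lemma}\label{lem:chernoff}
Let $Y$ be a sum of independent $0/1$ random variables with mean $m$. Then
$\Pr[Y\le m/2]\le e^{-m/8}$, and $\Pr[Y\ge R]\le2^{-R}$ for every $R\ge6m$.
\end{lemma}

\end{document}
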